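\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\R}{\mathbf{R}}
\newcommand{\B}{\mathbf{B}}
\renewcommand{\S}{\mathbf{S}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\Sub}{\mathcal{S}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Pf}{\operatorname{Pf}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\II}{\mathrm{I\!I}}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\phi}{\varphi}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{note}[theorem]{Note}
\numberwithin{equation}{section}

\begin{document}

\title[A sharp Alexandrov--Bakelman--Pucci inequality]{A sharp Alexandrov--Bakelman--Pucci inequality\\ in Cartan--Hadamard manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

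\begin{abstract}
We show that in a Cartan--Hadamard manifold of dimension at most $7$ the Monge--Amp\`ere measure of a convex function, sorted by the length of the gradient, dominates its Euclidean counterpart. This gives the sharp Sobolev and isoperimetric inequalities for minimal submanifolds of codimension at most $2$ in these spaces. We also solve Gromov's rigidity problem for hypersurfaces of minimal total absolute curvature in dimensions at most $6$. The proof combines the Gauss--Bonnet formula with an obstacle problem which is adapted, by a fixed point argument, to the creases of its own solution.
\end{abstract}

\maketitle

\section{Introduction}
The method of Alexandrov, Bakelman, and Pucci rests on the fact that the gradient of a superlinear convex function maps $\R^n$ onto itself. In a curved space gradients at different points cannot be compared, but their lengths can. We show that this much of the principle survives nonpositive curvature, with no loss in the constant, up to dimension seven. Throughout, $M^n$ is a \emph{Cartan--Hadamard manifold}, i.e., a complete simply connected Riemannian manifold with nonpositive sectional curvature, and $n\geq2$.

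\begin{theorem}\label{thm:main}
Let $n\leq7$, and $f\colon M^n\to\R$ be a smooth convex function with $|\nabla f|\to\infty$ at infinity. Then for every Borel function $\phi\geq0$,
$$
\int_M\phi\big(|\nabla f|\big)\det\nabla^2f\;\geq\;\int_{\R^n}\phi\big(|\xi|\big)\,d\xi .
$$
\end{theorem}

Equality holds in $\R^n$, and no lower curvature bound is assumed. We will prove this for nonsmooth functions as well (Theorem \ref{thm:main2}), which is the form that applications require. The first application carries Brendle's inequality \cite{brendle2021} over to nonpositive curvature. Here $\B^k$ is the Euclidean unit ball, and $\vec H$ is the trace of the second fundamental form.

\begin{theorem}\label{thm:sobolev}
Let $n\leq 7$, and $\Sigma^k\subset M^n$ be a smooth compact submanifold, possibly with boundary, with $k\geq\max\{2,n-2\}$. Then every smooth function $g>0$ on $\Sigma$ satisfies
$$
\int_\Sigma\sqrt{|\nabla g|^2+g^2|\vec H|^2}+\int_{\partial\Sigma}g\;\geq\; k|\B^k|^{\frac1k}\Big(\int_\Sigma g^{\frac k{k-1}}\Big)^{\frac{k-1}k}.
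$$
In particular, if $\Sigma$ is minimal then $|\partial\Sigma|\geq k|\B^k|^{1/k}|\Sigma|^{(k-1)/k}$.
\end{theorem}

Applied to the indicator function of a convex hull, Theorem \ref{thm:main2} gives the Chern--Lashof inequality $\int_\Gamma|GK|\geq|\S^{n-1}|$ for closed hypersurfaces $\Gamma$, where $GK$ is the Gauss--Kronecker curvature. This inequality was asked for by Willmore--Saleemi \cite{willmore-saleemi}, and by Gromov \cite[p.~66]{bgs}, who also asked about the case of equality. Below dimension seven our estimates have room to spare, and this settles that case.

\begin{theorem}\label{thm:rigidity}
Let $n\leq 6$, and $\Gamma$ be a smooth closed connected hypersurface immersed in $M^n$ with $\int_\Gamma|GK|\leq|\S^{n-1}|$. Then $\Gamma$ is embedded, and bounds a convex body on which the curvature of $M$ vanishes.
\end{theorem}

For $n=3$, Theorem \ref{thm:rigidity} is due to Ghomi--Hoisington--Raffaelli--Stavroulakis \cite{ghrs}. Their proof uses a version of Schur's comparison theorem, which Ghomi--Stavroulakis \cite{gs-schur} then sharpened and extended to $\mathrm{CAT}(k)$ spaces. For $n\geq4$ the Chern--Lashof inequality for convex hypersurfaces has been obtained when the curvature is pinched \cite{ghomi-pinched}, has large nullity \cite{ghomi-nullity}, or is constant near $\Gamma$ \cite{gs-total}. See \cite{kleiner,ghomi-spruck} for its relation to the Cartan--Hadamard conjecture. That conjecture, which corresponds to $k=n$ in Theorem \ref{thm:sobolev}, was recently proved for $n=5$ \cite{cgw} and then in all dimensions \cite{openai1,openai2}. The filling inequality of \cite{openai2} applies to area minimizing submanifolds, but not to general minimal ones. For these Hoffman--Spruck \cite{hoffman-spruck} obtained a nonsharp constant. In nonnegative curvature the Alexandrov--Bakelman--Pucci method was developed by Cabr\'e \cite{cabre} and Brendle \cite{brendle2023}.

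To prove Theorem \ref{thm:main}, we apply the Gauss--Bonnet formula to the graph of $\nabla f$. As in \cite{ghomi-pinched}, the term linear in the curvature has a favorable sign while the quadratic term does not. So we push $f$ down, by solving an obstacle problem, until the linear term wins. The solution may have creases, where the linear term wins only after integration over the subdifferential, and only if the equation suits the shape of that set. A fixed point argument arranges this. Section \ref{sec:tensors} contains the algebraic estimates. Section \ref{sec:measures} develops curvature measures of convex functions, and Section \ref{sec:faces} proves the inequality needed on each subdifferential, which is where the dimension enters. Section \ref{sec:obstacle} solves the obstacle problem, and Section \ref{sec:main} establishes the main result. Theorems \ref{thm:sobolev} and \ref{thm:rigidity} are proved in Section \ref{sec:applications}.

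\section{Curvature Tensors}\label{sec:tensors}
In this section $R$ is an algebraic curvature tensor on $\R^d$ with \emph{nonnegative} sectional curvature. Our sign convention is $R_{ijij}=K_{ij}$, and $\rho$, $\tau$ are the Ricci and scalar curvatures. For a set $I$ of $2k$ indices let $\Pf_I$ be the Gauss--Bonnet integrand of the restriction of $R$ to these coordinates, normalized so that for a product of surfaces it is the product of their curvatures. The sums $\sigma_k:=\sum_{|I|=2k}\Pf_I$ do not depend on the orthonormal basis. They are given by \cite{sakai,gray}
$$
2\sigma_1=\tau,\qquad 8\sigma_2=\tau^2-4|\rho|^2+|R|^2,
$$
$$
48\sigma_3=\tau^3-12\tau|\rho|^2+3\tau|R|^2+16c_1+24c_2-24c_3+4c_4-8c_5,
$$
where $c_1:=\tr\rho^3$ and
\begin{align*}
c_2&:=\rho_{ij}\rho_{ab}R_{iajb},& c_3&:=\rho_{ij}R_{iabc}R_{jabc},\\
c_4&:=R_{ijab}R_{abpq}R_{pqij},& c_5&:=R_{iajb}R_{apbq}R_{piqj}.
\end{align*}
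Milnor showed that $\Pf_I\geq0$ when $|I|=4$ \cite{chern1955}. This fails for $|I|=6$ \cite{geroch}.

Let $X$ be a standard Gaussian vector, and $(R_X)_{ij}:=R_{iajb}X_aX_b$ be the Jacobi operator. Since $R_X\geq0$, we have $\Delta(X):=(\tr R_X)^2-\tr R_X^2\geq0$. For $d\geq4$ set
$$
\gamma_d:=\sqrt{\frac{6d}{5(d-2)}},\qquad\text{so that}\qquad\gamma_4^2=\tfrac{12}5,\quad\gamma_5^2=2,\quad\gamma_6^2=\tfrac95,\quad\gamma_7^2=\tfrac{42}{25}.
$$

\begin{lemma}\label{lem:quadratic}
$\sigma_1\geq\gamma_d\sqrt{\sigma_2}$.
\end{lemma}
\begin{proof}
Wick's formula gives $D_0:=\E\Delta=\tau^2+|\rho|^2-\frac32|R|^2$. So
\begin{equation}\label{eq:sigma2}
24\sigma_2=5\tau^2-10|\rho|^2-2D_0 .
\end{equation}
Now use $D_0\geq0$ and $|\rho|^2\geq\tau^2/d$.
\end{proof}

\begin{lemma}\label{lem:cubic}
If $d\leq7$ then $-\sigma_3\leq\frac13\sigma_1\sigma_2$. If $d=6$ then
\begin{equation}\label{eq:cubic}
-\sigma_3\leq\tfrac89\,\sigma_2\big(\sigma_1-\gamma_6\sqrt{\sigma_2}\big).
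\end{equation}
\end{lemma}
\begin{proof}
Let $d=6$, and $Q$ be the curvature tensor whose sectional curvature on a plane is the value of $\Pf$ on the orthogonal complement. It is a multiple of the Hodge dual of $R\wedge R$ \cite{labbi}. Then $Q_X\geq0$, $\langle R,Q\rangle=12\sigma_3$, and $\operatorname{Ric}_Q(e,e)=\sigma_2(R|_{e^\perp})$ for unit vectors $e$. In an eigenbasis of $\rho$, Wick's formula gives
$$
0\leq\E\tr(R_XQ_X)=\sum_i\rho_{ii}\,\sigma_2(R|_{e_i^\perp})+18\sigma_3 .
$$
Here $\rho_{ii}\leq\sigma_1$ and $\sum_i\sigma_2(R|_{e_i^\perp})=2\sigma_2$. Also $\sigma_2(R|_{e_i^\perp})\leq\frac12(\sigma_1-\rho_{ii})^2$ by Lemma \ref{lem:quadratic}. Hence
\begin{equation}\label{eq:two-bounds}
-\sigma_3\leq\min\big\{\tfrac19\sigma_1\sigma_2,\;\tfrac2{81}\sigma_1^3\big\}.
\end{equation}
Summing the first bound over the coordinate hyperplanes of $\R^7$ proves the first assertion.

For \eqref{eq:cubic} we may assume that $\sigma_1=3$. If $\sigma_2\leq3.8$, it follows from the first bound in \eqref{eq:two-bounds}. If $3.8\leq\sigma_2\leq4.45$, it follows from the second, because the right side of \eqref{eq:cubic} is concave in $\sigma_2$ and exceeds $2/3$ at both ends. It remains to show that $\sigma_3\geq0$ when $\sigma_2\geq4.45$. By Wick's formula,
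\begin{align*}
D_1&:=\E\big[\tr R_X\tr(\rho R_X)-\tr(\rho R_X^2)\big]=\tau|\rho|^2-c_1+2c_2-\tfrac32c_3,\\
D_2&:=\E\big[\Delta\tr R_X\big]=\tau^3+5\tau|\rho|^2-\tfrac32\tau|R|^2+8c_1-4c_2-6c_3,\\
D_3&:=\E\big[(\tr R_X)^3-\tr R_X^3\big]=\tau^3+6\tau|\rho|^2+7c_1-\tfrac92c_3-\tfrac72c_4+c_5,\\
D_4&:=\E\big[R_{iajb}(R_X)_{ij}(R_X)_{ab}\big]=c_2-\tfrac14c_4+2c_5 .
\end{align*}
Comparing coefficients,
$$
1296\,\sigma_3=105\big(\tau^3-6\tau|\rho|^2+8c_1\big)-76\tau D_0+416D_1+22D_2-24D_3-96D_4 .
$$
Let $\lambda$ be the largest eigenvalue of $\rho$, which also bounds the sectional curvatures. Diagonalizing $R_X$ shows that $D_1\geq0$, $D_3\leq\frac32D_2$, and $D_4\leq\lambda D_0$. Furthermore $D_2\leq\lambda\E[|X|^2\Delta]=10\lambda D_0$. Write $|\rho|^2=6+\eta^2$ with $\eta\geq0$. Then $\lambda\leq1+\eta$, and $D_0\leq6.6-5\eta^2$ by \eqref{eq:sigma2}. Since $c_1\geq|\rho|^4/\tau$, the expression in parentheses is at least $48-20\eta^2$. Thus
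\begin{align*}
1296\,\sigma_3&\geq105(48-20\eta^2)-(692+236\eta)(6.6-5\eta^2)\\
&\geq472.8-1557.6\,\eta+1360\,\eta^2,
\end{align*}
and the last quadratic has no real roots.
\end{proof}

\section{Curvature Measures of Convex Functions}\label{sec:measures}
From now on a \emph{convex function} is a lower semicontinuous geodesically convex function $f\colon M\to\R\cup\{\infty\}$ whose domain $\{f<\infty\}$ is bounded and nonempty. Functions given on a compact convex set are extended by $\infty$. The \emph{face} of $f$ at $x$ is the subdifferential
$$
\partial f(x):=\big\{\xi\in T_xM\mid f(y)\geq f(x)+\langle\xi,\log_xy\rangle\text{ for all }y\big\},
$$
and $\Lambda(f)\subset TM$ is the union of the faces. Let $|xy|$ denote distance. The point $J(y)$ which minimizes $f(x)+|xy|^2/2$ is a $1$-Lipschitz function of $y$ \cite[Sec.~2.2]{bacak}. So $y\mapsto(J(y),\log_{J(y)}y)$ parametrizes $\Lambda(f)$ as an oriented Lipschitz $n$-manifold, with inverse $\exp$. We write $f_i\to f$ if the maps $J$ converge locally uniformly. This is the case for uniform convergence on a fixed compact domain, for increasing limits, and for indicator functions of convex sets which converge in the Hausdorff sense.

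The \emph{$L$-envelope} $\inf_y(f(y)+L|xy|)$ is convex and $L$-Lipschitz on $M$, and has the same subgradients of length less than $L$ as $f$. In normal coordinates it becomes convex near the origin after adding $\delta|x|^2$, for any $\delta>0$. Consequently almost every tangent plane of $\Lambda(f)$ is \emph{nonnegative}. This means that, in the splitting of $TTM$ into horizontal and vertical parts, it is the graph of a symmetric operator $H$ with orthonormal eigenvectors $e_i$ and eigenvalues $\lambda_i\in[0,\infty]$. The \emph{rank} of the plane is the number of finite $\lambda_i$.

Let $R$ be the curvature tensor of $M$, and $D\xi$ be the vertical projection. Contracting $k$ copies of the curvature form of $-R/2$ and $n-2k$ copies of $D\xi$ with the volume element gives an $n$-form $\Theta_k$ on $TM$. We normalize it so that its value on the vectors $(e_i,\lambda_ie_i)$ is
$$
\sum_{|I|=2k}\Pf_I(-R/2)\prod_{i\notin I}\lambda_i .
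$$
Let $\mu_k=\mu_k(f)$ be the measure that $\Theta_k$ induces on $\Lambda(f)$. Then $\mu_0,\mu_1,\mu_2\geq0$, and $\mu_0$ is the \emph{Monge--Amp\`ere measure} of $f$. Likewise $\sum_{|I|=d}\prod_{i\notin I}\lambda_i$ defines a measure $m_d$, and $m:=\sum m_d$ is comparable to Hausdorff measure on $\Lambda(f)$. We use the same letters for the densities of these measures with respect to $m$, which are continuous functions of the plane. Call the plane \emph{definite} if no $\lambda_i$ vanishes, i.e., if $\mu_0>0$. Then $B:=H^{-1}$ is finite, its rank is that of the plane, and
$$
\mu_k=\sigma_k(B)\,\mu_0,\qquad m_n=\det B\;\mu_0,
$$
where $\sigma_k(B)$ is the invariant $\sigma_k$ of the tensor $-\frac12R(\sqrt B\,\cdot,\sqrt B\,\cdot,\sqrt B\,\cdot,\sqrt B\,\cdot)$. This tensor has nonnegative sectional curvature, and lives on the image of $B$. So Section \ref{sec:tensors} applies to it with any $d\geq\operatorname{rank}B$.

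\begin{lemma}\label{lem:basic}
\begin{enumerate}
\item[(i)] If $f_i\to f$ then the measures $\mu_k$, $m_d$ converge weakly. The mass $m\{|\xi|\leq2\}$ is bounded in terms of any ball containing the domain.
\item[(ii)] The measures of $f$ and of $g$ agree on $\Lambda(f)\cap\Lambda(g)$.
\item[(iii)] If $\phi_k$ are smooth functions of $s=|\xi|^2$ which vanish for large $s$, and $\phi_{k+1}'=-\phi_k$, then
\begin{equation}\label{eq:gauss-bonnet}
\sum_k(-1)^k\int_{\Lambda(f)}\phi_k\,d\mu_k=\int_{\R^n}\phi_0\,d\xi .
\end{equation}
\end{enumerate}
\end{lemma}
\begin{proof}
The parametrizations are locally uniformly Lipschitz, and Jacobian minors are weakly continuous, which gives (i); compare \cite{fu}. Two Lipschitz $n$-manifolds have the same tangent plane at almost every common point. The orientation is determined by the plane, since $d\exp$ is nonsingular on the connected set of nonnegative planes. This gives (ii).

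For $\phi_k=a^{-k}e^{-as}$ the form $\sum(-1)^k\phi_k\Theta_k$ is a multiple of the Thom form of Mathai--Quillen \cite{mq}, and is closed. Since this holds for all $a>0$, the form is closed whenever $\phi_{k+1}'=-\phi_k$. Sliding $J(y)$ along a geodesic to a fixed point $o$ gives a proper Lipschitz homotopy from $\Lambda(f)$ to $T_oM$. So (iii) follows from Stokes' theorem.
\end{proof}

\begin{lemma}\label{lem:touch}
For $\mu_0$-almost every $(x,\xi)\in\Lambda(f)$ and every $\delta>0$, there is a smooth function $v$ near $x$ with $v(x)=f(x)$, $\nabla v(x)=\xi$, $\nabla^2v(x)=(B+\delta)^{-1}$, and $v<f$ away from $x$.
\end{lemma}
\begin{proof}
Take a point where $\Lambda(f)$ has a definite tangent plane, and replace $f$ by an $L$-envelope with $L>|\xi|$. In normal coordinates $z$, the function $\tilde f:=f-f(x)-\langle\xi,z\rangle+\eta|z|^2/2$ is convex near $0$. Its Moreau envelope $\min_{z'}(\tilde f(z')+|z-z'|^2/\delta)$ lies below it, and has gradient $(B'+\delta/2)^{-1}z+o(z)$, where $B':=B(1+\eta B)^{-1}\leq B$. Integrate, and take $\eta$ small.
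\end{proof}

Let $\Sigma_j=\Sigma_j(f)$ be the set of points with a $j$-dimensional face. Over $\Sigma_j$ the tangent planes contain the directions of the face, so their rank is at most $n-j$. Next we describe how $\mu_2$ is spread over each face. See \cite{caravenna-daneri} for a related result on Lebesgue measure.

\begin{proposition}\label{prop:disintegration}
Let $4\leq n\leq7$ and $1\leq j\leq3$. Over $\Sigma_j$ we have
$$
\mu_2=\int_{\Sigma_j}p_x\,\mathcal H^j|_{\partial f(x)}\,d\vartheta(x),
$$
for a Borel measure $\vartheta$ and a Borel family of polynomials $p_x\not\equiv0$ of degree at most $3-j$, with $p_x\geq0$ on $\partial f(x)$. If $j=1$, then on each segment in $\partial f(x)$, parametrized by $u\in[-1,1]$, $p_x$ is a nonnegative combination of $(1-u)^2$, $(1+u)^2$, and $1-u^2$.
\end{proposition}
\begin{proof}
It suffices to consider $|\xi|<L$, so we replace $f$ by its $L$-envelope. Given $\delta>0$, work in a normal chart so small that the Christoffel symbols are at most $\delta/L$ and $g:=f+\delta|x|^2$ is convex. Split the coordinates as $x=(y,z)\in\R^{n-j}\times\R^j$, and covectors as $(\zeta,\eta)$. After a countable decomposition, we may confine ourselves to a Borel set $S\subset\Sigma_j$ with the following property. For $x\in S$, $\partial g(x)$ is the graph of an affine function $\zeta_x(\eta)$, of slope bounded in terms of $n$, over a convex set $P_x$ which contains a fixed simplex $\eta_0,\dots,\eta_j$. Then $x\in S$ is determined by $y$. The functions
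$$
g_\eta(y):=\min_z\big(g(y,z)-\langle\eta,z\rangle\big)
$$
are convex, and $\partial g_\eta(y)=\{\zeta_x(\eta)\}$ on $S_\eta:=\{x\in S\mid\eta\in P_x\}$.

Write $\eta=\sum c_i\eta_i$ with $\sum c_i=1$. For large $t_i$, the convex functions $g_\eta+\sum t_ig_{\eta_i}$ and $\sum(c_i+t_i)g_{\eta_i}$ have the same subdifferential on $S_\eta$. As in Lemma \ref{lem:basic}(ii), the minors of their Hessians agree there as measures. Both sides are polynomial in $t_i$, so we may set $t_i=0$. Thus on $S_\eta$ each $l\times l$ minor of $D^2g_\eta$ is a polynomial of degree at most $l$ in $\eta$, whose coefficients are fixed measures.

Now contract $\Theta_2$ with the $j$ directions of the face. By the coarea formula, $\mu_2$ is the integral in $\eta$ of the resulting form over the slices $\eta=\mathrm{const}$, which are the parts of $\Lambda(g_\eta)$ over $S_\eta$. On these slices $dz$ is a combination of the $dy$ with coefficients depending only on $x$, since the horizontal part of the tangent plane annihilates the face. There remain $n-4-j$ factors $D\xi$. Each is a combination of $d\zeta$ and $dy$, where the coefficients of $dy$ are affine in $\eta$. So the density along $P_x$ is a polynomial of degree at most $n-4-j$. It is nonnegative since $\mu_2\geq0$. Where it vanishes identically we set $\vartheta=0$ and $p_x=1$.

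The last assertion needs proof only for $n=7$. Then the density is $Q_x(H_\eta,H_\eta)$, where $H_\eta=D^2g_\eta-A_\eta$, the matrix $A_\eta$ is affine in $\eta$ with $|A_\eta|\leq C\delta$, and $Q_x$ is the polarization of $\sum\Pf_I\prod_{i\notin I}\lambda_i$ on the hyperplane orthogonal to the face. By simultaneous diagonalization and Milnor's inequality, $Q_x\geq0$ on pairs of positive semidefinite matrices. By smoothing, the mixed measure $Q_x(D^2g_{\eta'},D^2g_{\eta''})$ is then nonnegative. So on a segment $[\eta',\eta'']$ the coefficient of $1-u^2$ is
$$
\tfrac12Q_x(H_{\eta'},H_{\eta''})\geq-C\delta\big(dy+\Delta g_{\eta'}+\Delta g_{\eta''}\big).
$$
Since $\Delta g_\eta$ is affine in $\eta$, the measure in parentheses is at most a constant times the mass of $m$ on the segment per unit length. This bound does not depend on the chart, so we may let $\delta\to0$. The other two coefficients are values of $p_x$ at the endpoints, divided by $4$.
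\end{proof}

\section{Comparison on Faces}\label{sec:faces}
Fix a smooth function $\beta\geq0$ supported in $(0,1)$ with integral $1$. For $0<\epsilon<1/2$ put
$$
\phi_0(s):=\frac1\epsilon\,\beta\Big(\frac{s-1}\epsilon\Big),\qquad\phi_{k+1}(s):=\int_s^\infty\phi_k,\qquad r:=(1+\epsilon-s)_+,
$$
and regard these as functions of $\xi$ through $s=|\xi|^2$. Then $\phi_1=1$ on the unit ball, $\phi_2\leq r\phi_1$, and $\phi_3\leq r^2\phi_1/2$. For $|w|<1$ set
$$
h_w(\xi):=\frac{(1-\langle\xi,w\rangle)_+}{\sqrt{1-|w|^2}}.
$$
This is a convex function with $h_w^2\geq1-|\xi|^2$.

In this section $D\subset\R^n$ is a closed convex set of dimension $j\in\{1,2,3\}$, and $\omega:=p\,\mathcal H^j|_D$, where $p$ is as in Proposition \ref{prop:disintegration}. Let $w_0$ be the point of $D$ nearest to the origin, $a:=1-|w_0|^2$, and $\gamma:=\gamma_{7-j}$.

\begin{proposition}\label{prop:face}
Suppose that $a\geq\epsilon$. There is a point $w\in D$ with $1-|w|^2\geq a/4$, and a function
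\begin{equation}\label{eq:h}
h=c\max\big\{h_w,\;(h_w+l)/2\big\},
\end{equation}
with $1/2\leq c^2\leq1$ and $0\leq l\leq\sqrt a$, such that $q:=h^2+\epsilon$ satisfies
$$
\int\big(\phi_0q^2-\gamma\phi_1q+\phi_2\big)\,d\omega\leq C\epsilon\,\omega\{|\xi|\leq1\},
$$
where $C$ is an absolute constant. If $j=1$ then $c^2=2/\sqrt5$. If $D$ contains a ray in the direction $e$, then $\langle w,e\rangle\geq0$.
\end{proposition}

We first treat the limiting functional
$$
V(h):=\int h^4\,\delta(1-|\xi|^2)\,d\omega+\int_{|\xi|<1}\big(1-|\xi|^2-\gamma h^2\big)\,d\omega,
$$
where the first term is an integral over the part of $D$ on the unit sphere. We compute in polar coordinates about a point $w\in D$ with $a_w:=1-|w|^2>0$. Write $\xi=w+uTe$, where $|e|=1$ and $T=T(e)>0$ is chosen so that $u=1$ on the unit sphere. Call the ray \emph{full} if it reaches the sphere within $D$, and \emph{short} otherwise. With $b:=T\langle e,w\rangle/a_w$, which is less than $1/2$, we have
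\begin{equation}\label{eq:ray}
1-|\xi|^2=a_w(1-u)\big(1+(1-2b)u\big),\qquad h_w^2=a_w(1-bu)^2 .
\end{equation}
The difference of these is $a_w(1-b)^2u^2$, and $d\omega=T^ju^{j-1}p\,du\,de$. Along each ray $p(u)/u^{3-j}$ is nonincreasing. Put $\kappa:=\gamma c^2$. If $\kappa\geq1$, then short rays contribute at most $0$ to $V(ch_w)$, while a full ray contributes $a_wT^j$ times
\begin{equation}\label{eq:full}
\frac{c^4}2(1-b)^3p(1)-\int_0^1\big[(\kappa-1)(1-bu)^2+(1-b)^2u^2\big]p(u)\,u^{j-1}du .
\end{equation}

\begin{lemma}\label{lem:j12}
If $j\leq2$, there are $w$ and $c$ as in Proposition \ref{prop:face} with $V(ch_w)\leq0$.
\end{lemma}
\begin{proof}
Suppose that $j=2$, so $p$ is affine. Take $c^2=1/\sqrt2$, so that $\kappa=1$, and let $w$ maximize $p^{2/5}(1-|\xi|^2)$ on $D$. Comparison with the midpoint of $ww_0$ shows that $a_w\geq a/4$. Along a ray $p=p(w)(1+\sigma u)$, where $\sigma\leq5b$ by the choice of $w$. If the ray is infinite then $\sigma\geq0$, so $\langle w,e\rangle\geq0$. If it is full then $\sigma\geq-1$, and \eqref{eq:full} equals
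$$
\tfrac1{20}\,p(w)(1-b)^2\big(\sigma-5b(1+\sigma)\big).
$$
This is nonpositive, since $5b(1+\sigma)\geq\sigma+\sigma^2$.

Suppose that $j=1$. Take $c^2=2/\sqrt5$, so that $\kappa=6/5$ and $c^4/2=2/5$. Let $I$ be the part of $D$ in the closed unit ball. If no endpoint of $I$ lies on the sphere, take $w=w_0$; then all rays are short. If both do, take $w=w_0$ again. Then $b=0$, and $V$ is a positive multiple of
$$
\tfrac25\big(p(1)+p(-1)\big)-\int_{-1}^1\big(\tfrac15+u^2\big)p\,du,
$$
which vanishes for $p=(1\pm u)^2$ and is negative for $p=1-u^2$. If exactly one endpoint lies on the sphere, let $w$ be three quarters of the way along $I$ toward it. Then $a_w\geq a/4$ by concavity of $1-|\xi|^2$. On the full ray $b\geq1/3$ and $p(u)\geq(3+u)^2p(1)/16$. So \eqref{eq:full} is at most $(1-b)^2p(1)(\frac4{15}-\frac{47}{160})\leq0$. The claim about rays holds for $w_0$ since it is the nearest point, and in the last case since $b>0$.
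\end{proof}

\begin{lemma}\label{lem:j3}
If $j=3$, then $V(h)\leq0$ for $h$ given by \eqref{eq:h} with $w=w_0$, $l=\sqrt a$, and either $\kappa=4/5$ or $\kappa=1$.
\end{lemma}
\begin{proof}
Here $p$ is constant, $0\leq b<1/2$, and $h=c\sqrt a(1-bu/2)$ on $D$ in the unit ball. Also $c^2=\kappa/\gamma_4>1/2$. Normalize $\omega$ so that the unit ball has measure $1$. Let $z$ be the measure of the union of the full rays, and $P$ be the union of the short ones.

A full ray contributes $aT^3I(b)$, where
$$
I(b)=\frac{5\kappa^2}{24}\,\frac{(1-b/2)^4}{1-b}+\frac2{15}-\frac b{10}-\kappa\Big(\frac13-\frac b4+\frac{b^2}{20}\Big).
$$
Since $(1-b/2)^4/(1-b)=1-b+b^2/2+b^4/(16(1-b))$, the quotient $(I(b)-I(0))/b$ is increasing for both values of $\kappa$. It is negative at $b=1/2$. So the full rays contribute at most $3aI(0)z$, where $I(0)=0$ for $\kappa=4/5$, and $I(0)=1/120$ for $\kappa=1$. On $P$, \eqref{eq:ray} shows that the integrand is at most $a$ times
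$$
1-\kappa-u^2+bu(2u-1)\leq1-\kappa-\chi(u),\qquad\chi(u):=\min\{u^2,u/2\}.
$$

Let $v(\varrho):=\omega\{u\leq\varrho\}$. The sets $\{u\leq\varrho\}$ are homothetic balls, so $v^{1/3}$ is concave by the Brunn--Minkowski inequality. Since $v(1)=1$ and $v'(1^-)\geq3z$, we get $v(\varrho)\leq(1-z+z\varrho)^3$. The full rays account for $z\varrho^3$ of this. Hence
$$
\omega\big(P\cap\{u>\varrho\}\big)\geq\int_\varrho^13z\big[(1-z+zu)^2-u^2\big]du\geq z(1-z)\int_\varrho^16u(1-u)\,du .
$$
As $\chi$ is increasing and $\int_0^16u(1-u)\chi\,du=73/320$, we conclude that
$$
V/a\leq3I(0)z+(1-\kappa)(1-z)-\tfrac{73}{320}\,z(1-z).
$$
This is nonpositive for $\kappa=4/5$ if $z\geq8/9$, and for $\kappa=1$ if $z\leq8/9$.
\end{proof}

It remains to pass from $V$ to the smooth weights.

\begin{proof}[Proof of Proposition \ref{prop:face}]
Take $h$ from the last two lemmas, with $l=0$ if $j\leq2$. Each $\xi\in D$ has $|\xi-w_0|^2\leq|\xi|^2-|w_0|^2$. So if $|\xi|^2\leq1+\epsilon$, then
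\begin{equation}\label{eq:bounded}
2\big|1-\langle\xi,w\rangle\big|=\big||\xi-w|^2+(1-|\xi|^2)+(1-|w|^2)\big|\leq8a,\quad\text{and}\quad h_w\leq8\sqrt a .
\end{equation}
Now use polar coordinates about $w_0$. Only full rays meet the support of $\phi_0$. There $ds/du\geq2a(1-b)\geq a$, so $1\leq u\leq1+\epsilon/a$, and $u^{j-1}p(u)\leq(1+3\epsilon/a)p(1)$. By \eqref{eq:bounded}, $h$ and $|dh/du|$ are at most $C\sqrt a$ there, which gives $q^2\leq h(1)^4+Ca\epsilon$. So on this ray the integral of $\phi_0q^2$ exceeds the first term of $V$ by at most $C\epsilon T^jp(1)$. The part of the ray in the unit ball has measure at least $T^jp(1)/3$, and the part in $\{1\leq s\leq1+\epsilon\}$ has measure at most $4T^jp(1)$. Finally $\phi_2-\gamma\phi_1q$ is at most $1-|\xi|^2-\gamma h^2+\epsilon$ in the unit ball, and at most $\epsilon$ outside it.
\end{proof}

\section{An Obstacle Problem}\label{sec:obstacle}
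Let $4\leq n\leq7$. Fix $t\in(0,1]$, a smooth convex body $\Omega\subset M$ whose boundary $\Gamma$ has positive definite second fundamental form, and a smooth convex function $\psi$ on $\Omega$. Let $\nu$ be the outward normal of $\Gamma$. For positive definite $H$ on $T_xM$ set
$$
G(H):=\min\big\{\sigma_2(H^{-1})^{-1/4},\;t^{-1}(\det H)^{1/n}\big\}.
$$
Any two such forms can be diagonalized in a common basis. In that basis $\sigma_2(H^{-1})$ is a nonnegative combination of reciprocals of products of four diagonal entries. So it is convex and nonincreasing in $H$. Thus $G$, being homogeneous of degree one, is concave and nondecreasing.

Choose a smooth function $\psi_0$ which is negative inside $\Omega$, has $\psi_0=0$ and $\nabla\psi_0=\nu$ on $\Gamma$, and has positive definite Hessian near $\Gamma$. Choose $\delta_0>0$ such that $G(\nabla^2\psi_0)>2\delta_0$ near $\Gamma$, and $G(\mathrm{Id})>2\delta_0$ on $\Omega$. Put $d_o(x):=|ox|^2/2$, so that $\nabla^2d_o\geq\mathrm{Id}$.

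A \emph{profile} is a continuous function $h>0$ on $TM|_\Omega$, convex in $\xi$ and with $h^2\geq r/2$, whose slope $h^\infty(x,\eta):=\lim_{\lambda\to\infty}h(x,\lambda\eta)/\lambda$ is continuous and satisfies
\begin{equation}\label{eq:slopes}
h^\infty(x,\nu)<\delta_0\ \text{ on }\Gamma,\qquad h^\infty(x,\nabla d_o)<\delta_0\ \text{ on }\Omega,
\end{equation}
for some $o\in\Omega$. Note that $h(x,\xi+\eta)\leq h(x,\xi)+h^\infty(x,\eta)$. Let $\Sub(h)$ consist of the smooth functions $v\leq\psi$ on $\Omega$ with $\nabla^2v>0$ and $G(\nabla^2v)>h(x,\nabla v)$. Set $f_h:=\sup\Sub(h)$ and $q:=h^2$.

\begin{proposition}\label{prop:obstacle}
The function $f_h$ is convex, equals $\psi$ on $\Gamma$, and is a uniform limit of members of $\Sub(h)$. Furthermore:
\begin{enumerate}
\item[(i)] For $v\in\Sub(h)$, the tangent planes of $\Lambda(v)$ are definite, with $q^2\sigma_2(B)\leq1$ and $t^nq^{n/2}\det B\leq1$.
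\item[(ii)] On the part of $\Lambda(f_h)$ where $f_h<\psi$, we have $\mu_0\leq q^2\mu_2+t^nq^{n/2}m_n$.
\item[(iii)] If profiles $h_i$ converge to $h$ locally uniformly, then $f_{h_i}\to f_h$ uniformly.
\end{enumerate}
\end{proposition}
\begin{proof}
Let $\max_\eta$ be the regularized maximum, which lies between $\max$ and $\max+\eta$, and equals $\max$ when its arguments differ by at least $\eta$. The gradient of $\max_\eta(v_1,v_2)$ is a convex combination of those of $v_1$, $v_2$, and its Hessian is at least the same combination of their Hessians. Since $G$ is concave and $h$ is convex, $\max_\eta$ preserves the inequality $G>h$, as do convex combinations. In particular $\max_\eta(v_1,v_2)-\eta\in\Sub(h)$ if $v_1,v_2\in\Sub(h)$.

By \eqref{eq:slopes}, for large $\lambda$ the inequality $G>h$ holds for $\lambda d_o-C$ on $\Omega$, and for $\psi+\lambda\psi_0$ in a fixed collar of $\Gamma$. Choose the first function below $\psi-2$, and then increase $\lambda$ in the second. Their regularized maximum is a function $v_h\in\Sub(h)$ with $v_h=\psi$ on $\Gamma$. Any $v\in\Sub(h)$ may be replaced by $\max_\eta(v-2\eta,v_h)$, which equals $v_h$ near $\Gamma$. By convexity its gradient is bounded by that of $v_h$ on $\Gamma$. So $f_h$ is the supremum of an equi-Lipschitz family which is directed up to arbitrarily small errors. This gives the first assertions.

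For large $i$, $v_h$ satisfies the inequalities for $h$ and $h_i$ with a uniform margin. So if $v$ has bounded gradient and belongs to one of $\Sub(h)$, $\Sub(h_i)$, then $(1-\eta_i)v+\eta_iv_h$ belongs to the other, where $\eta_i\to0$. This proves (iii).

Assertion (i) is clear over the interior of $\Omega$. Over $\Gamma$, $\Lambda(v)$ consists of the vectors $\nabla v+\lambda\nu$ with $\lambda\geq0$. Its tangent plane there is the limit of the graphs of $\nabla^2(v+\lambda\psi_0)+N\nu\otimes\nu$ as $N\to\infty$. On these $G\geq G(\nabla^2v)+2\lambda\delta_0>h(x,\nabla v+\lambda\nu)$.

If (ii) fails, Lemma \ref{lem:touch} gives an interior point $x$ with $f_h(x)<\psi(x)$, and a function which touches $f_h$ strictly from below at $x$ and satisfies $G>h$ near $x$. Raise it slightly, and take its regularized maximum with a member of $\Sub(h)$ close to $f_h$. The result lies in $\Sub(h)$ and exceeds $f_h$ at $x$, which is impossible.
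\end{proof}

\section{The Main Result}\label{sec:main}
We now prove the following general form of Theorem \ref{thm:main}.

\begin{theorem}\label{thm:main2}
Let $n\leq7$, and $f$ be a convex function on $M^n$ in the sense of Section \ref{sec:measures}. Then for every Borel function $\phi\geq0$,
$$
\int_{\Lambda(f)}\phi\big(|\xi|\big)\,d\mu_0\geq\int_{\R^n}\phi\big(|\xi|\big)\,d\xi .
$$
\end{theorem}

Theorem \ref{thm:main} follows by restricting $f$ to large balls centered at a minimum point, since the subgradients on their boundaries are long.

We keep the setting of Section \ref{sec:obstacle}. Put $\theta:=0$ if $n=7$, and $\theta:=1/20$ if $n\leq6$. Put $C_0:=130$. Constants $C$ depend only on a ball containing $\Omega$.

Call a plane \emph{admissible} if it is definite and $r^2\sigma_2(B)\leq4$. By Proposition \ref{prop:obstacle}(i), the tangent planes of $\Lambda(v)$ are admissible for all profiles $h$ and $v\in\Sub(h)$. Let $\mathcal P$ be the closure of the set of admissible planes over $\{x\in\Omega,\ |\xi|\leq3/2\}$, which is compact. On $\mathcal P$ we have $r^2\mu_2\leq4\mu_0$. So where $r\mu_2>0$ the plane is admissible, and there we set
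$$
\gamma:=\sigma_1(B)/\sqrt{\sigma_2(B)},\qquad E_q:=(1-\theta)\phi_1\gamma q\,\mu_2+\phi_3\mu_3 ,
$$
for any number $q\geq r/2$. Elsewhere we set $E_q:=0$. On a definite plane with $q^2\sigma_2(B)\leq1$,
\begin{equation}\label{eq:E}
(1-\theta)\phi_1\mu_1+\phi_3\mu_3\geq E_q .
\end{equation}
Indeed $\mu_1\geq\gamma q\mu_2$ if $\sigma_2>0$, and $\sigma_3\geq0$ by Lemma \ref{lem:cubic} if $\sigma_2=0$.

\begin{lemma}\label{lem:pointwise}
On $\mathcal P$ we have $E_q\geq0$. If $q\geq3r/2$ then $E_q\geq\phi_2\mu_2$. If the plane has rank at most $n-j$, where $1\leq j\leq3$, and $q\geq8r/9$ in case $j=1$, then $E_q\geq\gamma_{7-j}\phi_1q\mu_2$.
\end{lemma}
\begin{proof}
We may assume that $r\mu_2>0$. Recall that $\phi_3\leq r^2\phi_1/2$ and $\sqrt{\sigma_2}\leq2/r$. By Lemma \ref{lem:cubic}, $\phi_3\mu_3\geq-\phi_1\gamma\mu_2r/3$. Since $\gamma\geq\gamma_7$ and $\phi_2\leq r\phi_1$, this gives the first two claims.

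If the rank is at most $5$ then $\mu_3=0$, and the last claim follows from Lemma \ref{lem:quadratic}. For $n\leq6$ we use here that $0.95\gamma_5\geq\gamma_6$ and $0.95\gamma_4\geq\gamma_5$. In the remaining case $n=7$ and $j=1$. Then \eqref{eq:cubic} gives $\phi_3\mu_3\geq-\frac89r\phi_1(\gamma-\gamma_6)\mu_2\geq-q\phi_1(\gamma-\gamma_6)\mu_2$.
\end{proof}

For a continuous function $q\geq r/2$ on $TM|_\Omega$ define on $\mathcal P$
$$
W_q:=\phi_0\big(q^2\mu_2+q^{n/2}m_n\big)+\phi_2\mu_2-E_q+\phi_1(q-C_0)_+^4 .
$$
It is convex in $q$. It is upper semicontinuous on $\mathcal P$, because $E_q\geq0$ is continuous where $r\mu_2>0$ and vanishes elsewhere.

Let $\X$ be the set of convex $2$-Lipschitz functions on $\Omega$ which vanish at a fixed point. It is a compact convex subset of $C(\Omega)$. For a convex function $f$ on $\Omega$, let $\hat f\in\X$ be the restriction of its $2$-envelope, normalized by adding a constant. Then $\Lambda(\hat f)=\Lambda(f)$ in $\{|\xi|<2\}$.

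\begin{lemma}\label{lem:local}
Each $f_0\in\X$ has an open neighborhood $U\subset\X$ and a profile $\sqrt q$ with two properties. First, \eqref{eq:slopes} holds whenever $o$ is a minimum point of some $f\in U$. Second, $\int_{\Lambda(v)}W_q\,dm\leq C\epsilon$ for all $v$ with $\hat v\in U$ whose tangent planes are admissible.
\end{lemma}
\begin{proof}
For each $x\in\Omega$ we choose parameters $(c,l,w)$ in \eqref{eq:h}, and put $q:=h^2+\epsilon$. Let $j$, $w_0$, and $a$ refer to the face $D=\partial f_0(x)$.
\begin{enumerate}
\item[(A)] If $a<\epsilon$, take $c=1$, $l=0$, and $w=\sqrt{1-\epsilon}\,w_0/|w_0|$.
\item[(B)] If $a\geq\epsilon$ and $1\leq j\leq3$, use Proposition \ref{prop:face} with $p=p_x$.
\item[(C)] Otherwise take $c=\sqrt2$, $l=0$, and $w=w_0$.
\end{enumerate}
These are Borel choices, with values in the compact convex set given by $1/2\leq c^2\leq2$, $0\leq l\leq1$, and $|w|^2\leq1-\epsilon/4$. For all parameters in this set $\sqrt q$ is convex, $q\geq r/2$, and $W_q$ is bounded by a constant depending on $\epsilon$.

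In all cases $w$ is a nonnegative multiple of a point of $D$. So $\langle w,\nabla d_o\rangle\geq0$ for every minimum point $o$ of $f_0$. Faces over $\Gamma$ contain a ray in the direction $\nu$, so there $\langle w,\nu\rangle\geq0$. By Lusin's theorem the parameters are continuous on a compact set $Z\subset\Omega$, with $Z\setminus\Gamma$ compact as well, such that the part of $\Lambda(f_0)\cap\{|\xi|\leq2\}$ over $\Omega\setminus Z$ has $m$-measure as small as we like. Extend them continuously to $\Omega$, and multiply $w$ by a cutoff function which equals $1$ on $Z$ and is supported very close to $Z$. The slope of $\sqrt q$ in the direction $\eta$ is $c\langle-\eta,w\rangle_+/\sqrt{1-|w|^2}$. So \eqref{eq:slopes} holds for all minimum points of $f_0$, and therefore for those of nearby functions.

Now let $v_i$ have admissible tangent planes, with $\hat v_i\to f_0$. Lift the measures $m(v_i)$ to $\mathcal P$, and let $\tilde m$ be a weak limit. Then $\limsup\int W_q\,dm(v_i)\leq\int W_q\,d\tilde m$ along the subsequence, so it suffices to bound the right side. By Lemma \ref{lem:basic}(i), the measures $\mu_2\tilde m$ and $m_d\tilde m$ project to $\mu_2(f_0)$ and $m_d(f_0)$. In particular, over $\Sigma_j(f_0)$ the measure $\tilde m$ is carried by planes of rank at most $n-j$.

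The part over $\Omega\setminus Z$ contributes at most $\epsilon$, by the choice of $Z$. Over $Z$, \eqref{eq:bounded} shows that $q\leq C_0$ on $D\cap\{r>0\}$, so the last term of $W_q$ vanishes. In case (A) we have $q,r\leq2\epsilon$ on this set, and $\phi_0\leq C/\epsilon$. So $W_q\leq C\epsilon$. In case (C) with $j\geq4$, the densities $\mu_2$ and $m_n$ vanish, so $W_q=0$. In case (C) with $j=0$, we have $\phi_0=0$ and $q=2a+\epsilon\geq3r/2$ at $w_0$. So $W_q\leq0$ by Lemma \ref{lem:pointwise}. In case (B), $m_n=0$, and $q\geq8r/9$ if $j=1$. So Lemma \ref{lem:pointwise} gives
$$
W_q\leq\big(\phi_0q^2-\gamma_{7-j}\phi_1q+\phi_2\big)\mu_2 .
$$
By Propositions \ref{prop:disintegration} and \ref{prop:face}, the integral of this is at most $C\epsilon\,\mu_2\{|\xi|\leq1\}\leq C\epsilon$.
\end{proof}

\begin{proposition}\label{prop:key}
There is a profile $h$ such that $f=f_h$ and $q=h^2$ satisfy
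$$
\int_{\Lambda(\psi)}\phi_0\,d\mu_0+C\epsilon\;\geq\;\int_{\R^n}\phi_0\,d\xi+\theta\int_{\Lambda(f)}\phi_1\,d\mu_1+\int_{\Lambda(f)}\phi_1(q-C_0)_+^4\,dm .
$$
\end{proposition}
\begin{proof}
Cover $\X$ by finitely many neighborhoods $U_i$ from Lemma \ref{lem:local}, with functions $q_i$. Let $\chi_i$ be a subordinate partition of unity. For $g\in\X$ set
$$
h_g:=\Big(\sum\chi_i(g)\,q_i\Big)^{1/2}.
$$
This is convex in $\xi$, being the norm of a vector of nonnegative convex functions. It satisfies \eqref{eq:slopes} with $o$ a minimum point of $g$. So it is a profile. By Proposition \ref{prop:obstacle}(iii), $g\mapsto\hat f_{h_g}$ is a continuous map of $\X$ to itself. By Schauder's theorem it has a fixed point $g$. Let $h:=h_g$, and let $v_k\in\Sub(h)$ converge uniformly to $f$.

For large $k$, $\hat v_k$ lies in each $U_i$ with $\chi_i(g)>0$. Since $W_q\leq\sum\chi_i(g)W_{q_i}$, we get $\int_{\Lambda(v_k)}W_q\,dm\leq C\epsilon$. Combining this with \eqref{eq:gauss-bonnet} and \eqref{eq:E} for $v_k$ gives
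\begin{multline*}
\int_{\R^n}\phi_0\,d\xi+\theta\int\phi_1\,d\mu_1+\int\phi_1(q-C_0)_+^4\,dm\\
\leq\int\phi_0\big(d\mu_0-q^2d\mu_2-q^{n/2}dm_n\big)+C\epsilon,
\end{multline*}
where the unmarked integrals are over $\Lambda(v_k)$. By Lemma \ref{lem:basic}(i) the same holds for $f$. On the right, the part where $f<\psi$ is nonpositive by Proposition \ref{prop:obstacle}(ii). The remaining part of $\Lambda(f)$ lies in $\Lambda(\psi)$, and Lemma \ref{lem:basic}(ii) applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main2}]
For $n\leq3$ this follows from \eqref{eq:gauss-bonnet}, since $\mu_1\geq0$ and there are no further terms. Let $n\geq4$, and first suppose that $f=\psi$ on $\Omega$ as above. The function $F(s):=\mu_0\{|\xi|^2\leq s\}$ is nondecreasing. If it is differentiable at $1$, then letting $\epsilon\to0$ in Proposition \ref{prop:key} gives $F'(1)\geq|\S^{n-1}|/2$. Applying this to $\psi/\sqrt s$ gives $F'(s)\geq|\S^{n-1}|s^{n/2-1}/2$ almost everywhere, which is the desired inequality.

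In general let $\Omega$ be a large ball. The $L$-envelopes of $f$ increase to $f$. They are uniform limits on $\Omega$ of smooth convex functions, by adding a small multiple of $d_o$ and smoothing \cite{greene-wu}. So Lemma \ref{lem:basic}(i) gives the inequality for continuous $\phi$ with compact support, and hence for all $\phi\geq0$.
\end{proof}

\section{Minimal Submanifolds and Rigidity}\label{sec:applications}
We need to locate the Monge--Amp\`ere measure of a convex envelope.

\begin{lemma}\label{lem:contact}
Let $u$ be a continuous function on a compact set $X\subset M$, and $f$ be the largest convex function with $f\leq u$ on $X$. Then $\mu_0(f)$ is carried by the points over $\{x\in X\mid f(x)=u(x)\}$.
\end{lemma}
\begin{proof}
Otherwise Lemma \ref{lem:touch} gives a strictly convex function $v$ touching $f$ from below at a point outside this set. Replacing $f$ near that point by $\max\{f,v+\delta\}$, for small $\delta>0$, contradicts its maximality.
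\end{proof}

Suppose that $X$ is a submanifold and $u$ is $C^2$. At an interior contact point, each $\xi\in\partial f(x)$ has the form $\nabla u+y$, where $y$ is normal to $X$ and $\nabla^2u-\langle\II,y\rangle\geq0$. The vectors $\nabla u+y$ form an $n$-manifold in $TM$, which has the same tangent plane as $\Lambda(f)$ at almost every common point. So there
\begin{equation}\label{eq:density}
d\mu_0=\det\big(\nabla^2u-\langle\II,y\rangle\big)\,dy\,dx .
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:sobolev}]
We follow Brendle \cite{brendle2021}, with Theorem \ref{thm:main2} in place of his covering lemma. We may assume that $\Sigma$ is connected. Scale $g$ so that the left side of the inequality equals $k\int g^{k/(k-1)}$. We then need to show that $\int g^{k/(k-1)}\geq|\B^k|$. Let $u\in C^{2}(\Sigma)$ solve
$$
\operatorname{div}(g\nabla u)=kg^{\frac k{k-1}}-\sqrt{|\nabla g|^2+g^2|\vec H|^2},
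$$
with outward normal derivative $1$ on $\partial\Sigma$, and let $f$ be its convex envelope. At contact points on $\partial\Sigma$ all subgradients have length at least $1$. At interior contact points with $|\nabla u+y|<1$, the Cauchy--Schwarz inequality gives $\Delta u-\langle\vec H,y\rangle\leq kg^{1/(k-1)}$. So the determinant in \eqref{eq:density} is at most $g^{k/(k-1)}$. Thus, for $\phi\geq0$ vanishing on $[1,\infty)$,
$$
\int_{\R^n}\phi\big(|\xi|\big)\,d\xi\leq\int_\Sigma g^{\frac k{k-1}}\int_{\R^{n-k}}\phi\Big(\sqrt{|\nabla u|^2+|y|^2}\Big)\,dy\,dx .
$$
If $k=n$, take $\phi=1$ on $[0,1)$. If $k=n-1$, take $\phi(\varrho)=(1-\varrho^2)^{-1/2}$. Then the inner integral is at most $\pi$, and the left side is $\pi|\B^k|$. If $k=n-2$, let $\phi$ be the indicator function of $(\varrho,1)$. Then the inner integral is at most $\pi(1-\varrho^2)$, and the left side is $|\B^n|(1-\varrho^n)$. Let $\varrho\to1$, and use $n|\B^n|=2\pi|\B^k|$.
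\end{proof}

For a compact convex set $\Omega$, let $I_\Omega$ be the function equal to $0$ on $\Omega$. Then $\Lambda(I_\Omega)$ is a cone in each fiber. So there is a number $\G(\Omega)$, the \emph{total curvature}, such that
$$
\int_{\Lambda(I_\Omega)}\phi\big(|\xi|\big)\,d\mu_0=\frac{\G(\Omega)}{|\S^{n-1}|}\int_{\R^n}\phi\big(|\xi|\big)\,d\xi
$$
for all $\phi\geq0$. It is continuous in $\Omega$ by Lemma \ref{lem:basic}(i). Suppose that $\Omega$ is the closed convex hull of a closed immersed hypersurface $\Gamma$, and $n\leq7$. Then Theorem \ref{thm:main2}, Lemma \ref{lem:contact}, and \eqref{eq:density} with $u=0$ give
\begin{equation}\label{eq:chern-lashof}
|\S^{n-1}|\leq\G(\Omega)\leq\int_\Gamma|GK| .
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:rigidity}]
The convex hull $\Omega$ of $\Gamma$ has interior points, and $\G(\Omega)=|\S^{n-1}|$ by \eqref{eq:chern-lashof}. It suffices to show that $\Omega$ is flat. For then it is isometric to a convex body in $\R^n$, and the theorem of Chern--Lashof \cite{chern-lashof} shows that $\Gamma$ is its boundary. If $n\leq3$, take the product of $\Omega$ with a cube in $\R^{4-n}$. This preserves $\G/|\S^{n-1}|$, as one sees with a Gaussian $\phi$. So we may assume that $4\leq n\leq6$.

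Choose smooth convex bodies $\Omega_i\supset\Omega$, with positive definite second fundamental forms, which converge to $\Omega$ \cite{greene-wu}. Fix a small $t$, and let $\epsilon_i\to0$. Apply Proposition \ref{prop:key} on $\Omega_i$ with $\psi=0$, to obtain $f_i$ and $q_i$. Since $\G(\Omega_i)\to|\S^{n-1}|$ and $\theta>0$, on $\Lambda(f_i)\cap\{|\xi|\leq1\}$ we have
\begin{equation}\label{eq:vanish}
\int d\mu_1\to0,\qquad\int(q_i-C_0)_+^4\,dm\to0 .
\end{equation}
By Proposition \ref{prop:obstacle}(i) and weak continuity, $q_i\mu_2\leq\mu_1$ and $\mu_0\geq t^n(r/2)^{n/2}m_n$ on $\Lambda(f_i)$. The second inequality shows that $f_i\not\equiv0$, so $f_i<0$ in the interior. By the first, together with \eqref{eq:vanish} and Proposition \ref{prop:obstacle}(ii), the $\mu_0$-measure of the part of $\{|\xi|\leq1\}$ over the interior is at most $Ct^n+o(1)$.

Put $\tau_i:=-\min f_i$. Subgradients of $f_i$ on $\partial\Omega_i$ have length at least $\tau_i/\diam\Omega_i$. So Theorem \ref{thm:main2} gives
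$$
|\B^n|\min\{1,\;\tau_i/\diam\Omega_i\}^n\leq Ct^n+o(1).
$$
Thus $\tau_i\leq C_1t$ for large $i$, where $C_1$ does not depend on $t$. Let $\Omega^t$ be the set of points of $\Omega$ at distance at least $2C_1t$ from $\partial\Omega$. On $\Omega^t$ we have $|\nabla f_i|\leq1/2$. So the almost everywhere defined Hessian $H_i$ of $f_i$ satisfies $\det H_i\geq t^n(3/8)^{n/2}$ there. Also $\int_{\Omega^t}\tr H_i\leq C$ by Lemma \ref{lem:basic}(i). Put $S:=\sigma_1(-R/2)\geq0$. Since $\sigma_1(H_i^{-1})\geq S/(\tr H_i)^2$, \eqref{eq:vanish} shows that $\int_{\Omega^t}S/(\tr H_i)^2\to0$. By H\"older's inequality,
$$
\int_{\Omega^t}S^{1/3}\leq\Big(\int_{\Omega^t}\frac S{(\tr H_i)^2}\Big)^{1/3}\Big(\int_{\Omega^t}\tr H_i\Big)^{2/3}\to0 .
$$
So the scalar curvature, and hence every sectional curvature, vanishes almost everywhere on $\Omega^t$. Letting $t\to0$ shows that $\Omega$ is flat.
\end{proof}

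\begin{note}
The faces which matter have dimension up to $j=n-4$. Suppose that $D$ is a $j$-dimensional linear subspace, $p=1$, $\gamma=\gamma_4$, and $h=c$ is constant. Then $V$ is a positive multiple of
$$
\frac{c^4}2-\frac{\gamma_4c^2}j+\frac2{j(j+2)} .
$$
This takes negative values for $j\leq2$, has a double root for $j=3$, and is positive for $j\geq4$. So our method gives nothing for $n\geq8$. For $n=7$ it has no room to spare, and we have not settled the case of equality in \eqref{eq:chern-lashof} in that dimension.
\end{note}

\end{document}
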